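\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,latexsym,indentfirst}
\numberwithin{equation}{section}

\newtheorem{rema}{Remark}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}{Theorem}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dem}{\noindent\textbf{Proof. }}
\newcommand{\fim}{\hfill$\blacksquare$\medskip}

\title{The periodic ``good'' Boussinesq equation\\ at the scaling-critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

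\begin{abstract}
The periodic ``good'' Boussinesq equation is ill-posed in $H^s$ for $s<-1/2$, although its scaling exponent is $-3/2$. We show that a change of coordinates removes this gap. Every smooth real datum is the Miura image of a function $w$, which has one more derivative than $u$, and of a real parameter $\gamma$. We prove that the evolution of $w$ is well-posed in the critical space $H^{-1/2}(\T)$ for data of any size, locally in general and globally when $\gamma\le0$. In particular, $w_t=iw_{xx}+(\bar w^2)_x$ is globally well-posed in $H^{-1/2}(\T)$. The exponent is sharp.
\end{abstract}

\section{Introduction}

This paper concerns real solutions of the periodic problem for the ``good'' Boussinesq equation
\begin{equation}\label{GB}
\left\{
\begin{array}{l}
u_{tt}-u_{xx}+u_{xxxx}+(u^2)_{xx}=0,\quad x\in\T=\R/2\pi\Z,\\
u(0,x)=u_0(x),\quad u_t(0,x)=\partial_xv_0(x).
\end{array}\right.
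\end{equation}
The equation is completely integrable \cite{Z,Mc}, and some of its smooth solutions blow up \cite{KL}. We ask how far below $L^2$ its flow can be continued. We write $[f]$ for the mean of $f$ over $\T$, and
$$\widehat f(n)=[fe^{-inx}],\qquad \|f\|_{H^s}^2=\sum_n(1+|n|)^{2s}|\widehat f(n)|^2 .$$

On the line, local well-posedness (LWP) was proved by Bona and Sachs \cite{BS} for regular data, by Linares \cite{L} in $L^2$, by Farah \cite{F} for $s>-1/4$, and by Kishimoto and Tsugawa \cite{KTs} for $s>-1/2$. On the circle, Fang and Grillakis \cite{FG} reached $L^2$ with the method of Bourgain \cite{B}. Farah and Scialom \cite{FS} lowered the exponent to $s>-1/4$, and Oh and Stefanov \cite{OS} to $s>-3/8$. Kishimoto \cite{K} then proved LWP at $s=-1/2$ in both settings, and showed that the solution map is discontinuous for $s<-1/2$. Recently Harrop-Griffiths \cite{HG} (on the line) and Chen and Shan \cite{CS} (on the line and the circle) obtained global solutions for small data at $s=-1/2$.

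The function $U=u-\frac12$ solves $U_{tt}+U_{xxxx}+(U^2)_{xx}=0$. This equation is invariant under $U\mapsto\lambda^2U(\lambda^2t,\lambda x)$, so the critical exponent is $-3/2$, one derivative below Kishimoto's threshold. Our aim is to show that this gap comes from the choice of $(u,u_t)$ as coordinates. We use the following ones instead.

\begin{defi}\label{D1}
For $s\ge-1/2$, let $\PP^s$ be the set of pairs $(w,\gamma)\in H^s(\T;\C)\times\R$ such that $\gamma\,[\im w]=0$. We call its elements states. We set $E=0$ if $\gamma=0$, and otherwise
$$E=\gamma\,[e^{-\Phi}]\,e^{\Phi},\qquad\text{where }\ \Phi_x=2\im w .$$
\end{defi}

The modified equation and the Miura map are
\begin{gather}
w_t=iw_{xx}+\partial_x(\bar w^2-2E),\label{MB}\\
u=\tfrac12+4\im w_x-2|w|^2+2E,\label{MI}
\end{gather}
with $\gamma$ constant in time. For $\gamma=0$ this is the transformation of Fordy and Gibbons \cite{FoG}; see also Charlier and Lenells \cite{CL}. Related systems with exponential terms appear in \cite{MSY}. The parameter $\gamma$ is what allows us to reach all data.

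The map (\ref{MI}) loses one derivative. Thus Kishimoto's exponent corresponds to $w\in H^{1/2}$, and the scaling exponent to $w\in H^{-1/2}$. For $\gamma=0$, Gr\"unrock \cite{G} proved that (\ref{MB}) is globally well-posed in $L^2$, and Klaus \cite{Kl} proved a priori bounds in $H^s(\R)$ for $-1/2<s<0$. We know of no earlier well-posedness result for (\ref{MB}) in a negative Sobolev space.

Our results are the following.

\begin{theo}\label{T1}
Let $-1/2\le s<0$.
\begin{enumerate}
\item[$(i)$] Every point of $\PP^s$ has a neighborhood $\mathcal U$ and a time $T>0$ with the following property. Smooth data in $\mathcal U$ give smooth solutions of (\ref{MB}) on $[-T,T]$, and the solution map extends uniquely to a continuous map $\mathcal U\to C([-T,T];H^s(\T))$.
\item[$(ii)$] If $\gamma\le0$, smooth solutions are global. Their flow extends uniquely to a jointly continuous flow on $\PP^s\cap\{\gamma\le0\}$, and the orbit of every compact set is precompact.
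\end{enumerate}
In particular, $w_t=iw_{xx}+(\bar w^2)_x$ is globally well-posed in $H^{-1/2}(\T)$ for data of any size.
\end{theo}

\begin{theo}\label{T2}
Let $\gamma=0$. There are smooth data $w_0^N$ that converge to $w_0=e^{ix}$ in $H^s(\T)$ for every $s<-1/2$, and whose solutions do not converge to the solution with datum $w_0$ in $C([0,T];H^r(\T))$ for any $T>0$ and $r\in\R$.
\end{theo}

The next theorem transfers Theorem \ref{T1} to (\ref{GB}). Recall that the Lax operator of a solution, with $u_t=v_x$, is
\begin{equation}\label{LAX}
L=\partial_x^3+\tfrac12\left(u-\tfrac12\right)\partial_x+\tfrac14u_x+\tfrac1{4\sqrt3}v .
\end{equation}

\begin{theo}\label{T3}
\begin{enumerate}
\item[$(i)$] The map (\ref{MI}) sends smooth solutions of (\ref{MB}) to solutions of the Boussinesq equation. For every smooth real pair $(u_0,v_0)$, the solution of (\ref{GB}) is obtained in this way near $t=0$. If $(u_0,v_0)$ is small in $C^1$, one can take $\gamma<0$.
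\item[$(ii)$] Let $(w_0^N,\gamma^N)$ be smooth states that converge in $\PP^s$, $-1/2\le s<0$, and let $u^N$ be the corresponding Boussinesq solutions. There is $T>0$, arbitrary if all $\gamma^N\le0$, such that the $u^N$ exist on $[-T,T]$ and
$$u^N+2|w^N|^2\quad\text{converges in }C([-T,T];H^{s-1}(\T)).$$
The Lax operators converge as well. Namely, for each $\lambda\in\C$ the equations $L^Nf=\lambda f$ have bases of solutions that converge in $C([-T,T];L^2_{\rm loc}(\R))$, and the limits are linearly independent at each time.
\end{enumerate}
\end{theo}

In $(ii)$, the additive constant in $v$ is the one fixed by (\ref{FAC}) below. With $s=-1/2$, the theorem says that the Boussinesq flow extends continuously to Lax operators of the critical regularity $-3/2$.

Two limitations should be kept in mind. First, we do not claim that $u^N$ itself converges: the term $|w|^2$ has no meaning at a fixed time when $w\notin L^2$. The topology of $\PP^s$ is not a Sobolev topology on $(u,u_t)$, so there is no conflict with \cite{K}. Second, rough solutions are defined as limits of smooth ones, as in the work of Kappeler and Topalov \cite{KT} and of Killip and Vi\c san \cite{KV} on KdV.

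Reaching the critical space is unusual, even among integrable equations. It is known for the derivative nonlinear Schr\"odinger equation in $L^2(\R)$ \cite{HKNV}. The periodic Benjamin--Ono equation has the same scaling as (\ref{MB}) with $\gamma=0$, but it is well-posed for $s>-1/2$ and ill-posed at $s=-1/2$ \cite{GKT}.

The proof follows the general scheme of \cite{KV,KVZ}. Spectral invariants give compactness, and the flow is approximated by simpler maps that commute with it. The usual next step is to differentiate a Green's function along the flow. Here this produces integrals of the form $\int e^{f}g_x$ with $f,g\in H^{1/2}$, which are unbounded. We avoid them by taking the logarithm of a Floquet solution as the space variable. In that Lagrangian coordinate the singular term cancels, and the flow agrees to leading order with a Darboux transformation. The coordinate determines the solution only up to a translation, which we recover from a series over dyadic scales. This series converges in $H^{-1/2}$, and Theorem \ref{T2} exploits the same drift below $H^{-1/2}$.

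Darboux transformations \cite{MS} and their interpretation as small shifts of the times \cite{Mi} are classical. Following only the normal motion of a rough curve is in the spirit of Jerrard and Smets \cite{JS}.

Section 2 contains the algebraic identities, and Section 3 the spectral estimates. Theorems \ref{T1} and \ref{T3} are proved in Section 4, and the counterexample is given in Section 5.

\section{Preliminary Results}

A prime or $\partial$ denotes $\partial_x$, and $\|\cdot\|_q$ is the $L^q$ norm for the normalized measure on $\T$. We write $A\lesssim B$ if $A\le CB$. In this section all states are smooth.

Let $\omega=e^{2\pi i/3}$, take indices modulo $3$, and put
\begin{equation}\label{AJ}
a_j(\sqrt3\,t,x)=\tfrac2{\sqrt3}\re\big(\omega^{-j}w(t,x)\big).
\end{equation}
Then $a_1+a_2+a_3=0$, $a_1-a_2=2\im w$ and $|a|^2=2|w|^2$. We denote states by $Z=(a,\gamma)$, and from now on $t$ is the time variable of $a$. If $\gamma\ne0$, the function $E$ is characterized by
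$$E'=(a_1-a_2)E,\qquad [1/E]=1/\gamma .$$
Define
$$V_j=\tfrac23(a_{j-1}-a_j)'-\tfrac13|a|^2+\tfrac23E,\qquad H_j=\partial_t-\partial^2-V_j .$$
Then $V_{j+1}=V_j+2a_j'$ and $\sum_j(a_j'+a_j^2+V_j)=2E$. Separating real and imaginary parts, one finds that (\ref{MB}) is equivalent to
\begin{equation}\label{SYS}
\partial_ta_j=(a_j'+a_j^2+V_j)',\qquad j=1,2.
\end{equation}
The equation for $a_3$ has the additional term $-2E'$.

Equation (\ref{SYS}) says that $a_j$ has a primitive $\varphi_j$ with $H_je^{\varphi_j}=0$, for $j=1,2$. The function $p=e^{\varphi_2-\varphi_1}$ then satisfies
\begin{equation}\label{CL}
\partial_tp+(a_3p)'=0 .
\end{equation}
Hence, if $\gamma\neq0$, the mean $[p]$ is constant and $E$ is a constant multiple of $1/p$.

\begin{lemm}\label{L21}
Let $A=(\partial-a_3)(\partial-a_2)+E$ and
\begin{equation}\label{FAC}
L=(\partial-a_1)A .
\end{equation}
Along a solution of (\ref{SYS}) we have
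$$H_3(\partial-a_2)=(\partial-a_2)H_2,\qquad H_1A=AH_2,\qquad H_2L=LH_2 .$$
Moreover, $L$ has the form (\ref{LAX}) with $u$ given by (\ref{MI}), and $u$ solves the Boussinesq equation in the original time.
\end{lemm}

\dem For any functions $V$ and $\mu$,
\begin{equation}\label{INT}
(\partial_t-\partial^2-V-2\mu')(\partial-\mu)-(\partial-\mu)(\partial_t-\partial^2-V)=(\mu'+\mu^2+V)'-\partial_t\mu .
\end{equation}
Therefore $H_{j+1}(\partial-a_j)=(\partial-a_j)H_j$ for $j=1,2$, and $H_1(\partial-a_3)=(\partial-a_3)H_3+2E'$. From (\ref{CL}) we get the operator identity $H_1E=EH_2-2E'(\partial-a_2)$. The three relations follow.

Expanding the product gives $L=\partial^3+\frac32V_2\partial+\frac34V_2'+W$ for a real function $W$. The relation $H_2L=LH_2$ reads
$$\partial_tV_2=\tfrac43W',\qquad \partial_tW=-\tfrac14V_2'''-\tfrac32V_2V_2' .$$
Now take $u=\frac12+3V_2$ and $v=4\sqrt3\,W$, and undo the change of time in (\ref{AJ}).\fim

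\begin{lemm}\label{L22}
Every smooth state $Z$ generates a unique maximal smooth solution $S(t)Z$. The quantity $\|w\|_2^2-[E]$ is conserved, and the solution continues as long as $[E]$ stays bounded above. In particular, it is global if $\gamma\le0$.
\end{lemm}

\dem Gr\"unrock \cite[Theorem 3.1]{G} proved that, for functions supported in $|t|\le T$ and $0<\theta<1/4$,
$$\|\partial_x(\bar w_1\bar w_2)\|_{X_{0,-1/2}\cap Y_0}\lesssim T^\theta\|w_1\|_{X_{0,1/2}}\|w_2\|_{X_{0,1/2}} .$$
Here $X_{s,b}$ are the Bourgain spaces of the Schr\"odinger group, and $Y_0$ is the usual auxiliary space that gives continuity in time.

The extra term $E_x=2E\im w$ is Lipschitz on bounded subsets of $L^2$, and $\|E_x\|_{H^m}\le C(\gamma,\|w\|_{H^{m-1}})\|w\|_{H^m}$ for integers $m\ge1$. It therefore enters the contraction argument of \cite{G} as a forcing term in $L^2_tH^m_x$. We obtain a solution on an interval that depends only on $\gamma$ and $\|w_0\|_2$. By the Leibniz rule and induction on $m$, it stays in $H^m$ on that interval. Finally, $[u]=\frac12-2\|w\|_2^2+2[E]$ is conserved because $u_t=v_x$.\fim

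\begin{lemm}\label{L23}
Let $(u_0,v_0)$ be smooth and real, and let $L_0$ be its operator (\ref{LAX}). There are $\lambda_0\in\R$ and a smooth state such that $L_0-\lambda_0$ equals (\ref{FAC}). If $(u_0,v_0)$ is small in $C^1$, one can take $\gamma<0$.
\end{lemm}

\dem For large $\Lambda>0$, consider $e^{-\Lambda x}L_0e^{\Lambda x}$ on periodic functions. It differs from $(\partial+\Lambda)^3$ by an operator of norm $O(\Lambda)$ from $H^1$ to $L^2$, while
$$|(\Lambda+in)^3-\Lambda^3|\gtrsim|n|(\Lambda^2+n^2).$$
So it has a simple real eigenvalue $\lambda_0=\Lambda^3+O(\Lambda)$, whose eigenfunction and adjoint eigenfunction are $1+O(1/\Lambda)$ in $H^1$. This gives positive solutions $f$ of $L_0f=\lambda_0f$ and $f^*$ of $L_0^*f^*=\lambda_0f^*$, with reciprocal Floquet multipliers.

Put $a_2=f'/f$, $a_1=-(f^*)'/f^*$ and $a_3=-a_1-a_2$, so that $[a_1]=[a_2]$. The operator
$$L_0-\lambda_0-(\partial-a_1)(\partial-a_3)(\partial-a_2)$$
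has order at most one and annihilates $f$. Hence it equals $E(\partial-a_2)$ for a periodic function $E$. Its adjoint annihilates $f^*$, which gives $E'=(a_1-a_2)E$. Thus $E$ is as in Definition \ref{D1} for some $\gamma$, and $E(\partial-a_2)=(\partial-a_1)E$ as operators. This proves (\ref{FAC}).

For small data we take $\Lambda=0$ and perturb the simple eigenvalue $0$ of $\partial^3-\frac14\partial$. Then $a$ is small in $C^1$ and $E$ is close to $-\frac14$.\fim

We turn to the spectral problem. For $k>0$, the equation $L\psi_2=k^3\psi_2$ is equivalent to the system
\begin{equation}\label{SP}
\psi_1'=a_1\psi_1+k\psi_2,\qquad \psi_2'=a_2\psi_2+k\psi_3,\qquad \psi_3'=a_3\psi_3+k\psi_1-k^{-1}E\psi_2 .
\end{equation}
Let $e^{2\pi\Lambda(k)}$ be the spectral radius of its monodromy matrix, and put $\rho(k)=\Lambda(k)-k$.

\begin{defi}
Two states are isospectral if they have the same $\gamma$, the same mean $[a]$ and the same function $\Lambda$. A number $k>0$ is regular for $Z$ if (\ref{SP}) has a Floquet solution $\psi$ with multiplier $e^{2\pi\Lambda(k)}$ and positive components, and every Floquet solution with that multiplier is a multiple of $\psi$.
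\end{defi}

If $\gamma\le0$, the system (\ref{SP}) is irreducible and has nonnegative off-diagonal coefficients. By the Perron--Frobenius theorem, every $k$ is then regular.

For regular $k$ we define the periodic functions $r_j=\psi_{j+1}/\psi_j$, $\theta_j=\log r_j$ and $q_j=\psi_j'/\psi_j-a_j$. They satisfy $\theta_1+\theta_2+\theta_3=0$ and
\begin{gather}
q_1=kr_1,\qquad q_2=kr_2,\qquad q_3=kr_3-\frac{E}{kr_2},\label{Q}\\
\theta_j'=a_{j+1}-a_j+q_{j+1}-q_j,\qquad [q_j]=k+\rho(k)-[a_j].\label{RIC}
\end{gather}
In particular,
\begin{equation}\label{RHO}
3\rho(k)=k[G]-k^{-1}[E/r_2],\qquad\text{where }\ G=\sum_j(e^{\theta_j}-1-\theta_j)\ge0 .
\end{equation}

By Lemma \ref{L21}, along a solution of (\ref{SYS}) every solution of (\ref{SP}) at time $0$ extends to a solution of (\ref{SP}) at all times with $H_j\psi_j=0$. This extension preserves Floquet multipliers, so $S(t)Z$ is isospectral to $Z$. If $k$ stays regular, the positive Floquet solution stays positive.

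For $j=1,2$, the function $X=\log\psi_j-\varphi_j$ then satisfies $\partial_tX=X''+(X')^2+2a_jX'$. By (\ref{Q}) and (\ref{RIC}), this becomes
\begin{equation}\label{X}
X'=q_j,\qquad \partial_tX=q_j\,(q_{j+1}-a_{j+2}).
\end{equation}
The singular term $a_{j+2}X'$ is a transport term whose velocity does not depend on $k$. Section 4 rests on this fact.

Next we define the Darboux transformation. For $k$ regular for $Z$, put $Q_j=q_j(k)$, $\mu_j=a_j+Q_j$ and
$$B_kZ=(\tilde a,\gamma),\qquad \tilde a_j=a_j+\theta_j(k)'=\mu_{j+1}-Q_j .$$

\begin{lemm}\label{L24}
\begin{enumerate}
\item[$(i)$] If $\psi$ solves (\ref{SP}) for $Z$ with parameter $\ell$, then $\tilde\psi_j=(\mu_j-\partial)\psi_j$ solves (\ref{SP}) for $B_kZ$ with parameter $\ell$. The states $Z$ and $B_kZ$ are isospectral.
\item[$(ii)$] If $Z(t)$ solves (\ref{SYS}) and $k$ stays regular, then $B_kZ(t)$ solves (\ref{SYS}), with potentials $\tilde\varphi_j=\varphi_j+\log Q_j$, $j=1,2$. Moreover, $H_j\psi_j=0$ implies $\tilde H_j\tilde\psi_j=0$.
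\end{enumerate}
\end{lemm}

\dem Let $\tilde E=EQ_1/Q_2$, so that $\tilde E'=(\tilde a_1-\tilde a_2)\tilde E$. If $\gamma\ne0$, then (\ref{RIC}) gives $\big(1/(EQ_1)\big)'=1/E-1/\tilde E$. Hence $[1/\tilde E]=1/\gamma$, and $\tilde E$ is the function attached to $B_kZ$. From (\ref{Q}) and (\ref{RIC}), with $\theta=\theta(k)$, we also get
\begin{equation}\label{QD}
Q_1'=Q_1\theta_1',\qquad Q_2'=Q_2\theta_2',\qquad Q_3'=Q_3\theta_3'+\tilde E-E .
\end{equation}

We have
$$\tilde\psi_1=Q_1\psi_1-\ell\psi_2,\qquad\tilde\psi_2=Q_2\psi_2-\ell\psi_3,\qquad\tilde\psi_3=Q_3\psi_3-\ell\psi_1+\ell^{-1}E\psi_2 .$$
Differentiating and using (\ref{SP}) and (\ref{QD}), we find
$$(\partial-\tilde a_1)\tilde\psi_1=\ell\tilde\psi_2,\qquad(\partial-\tilde a_2)\tilde\psi_2=\ell\tilde\psi_3,\qquad(\partial-\tilde a_3)\tilde\psi_3=\ell\tilde\psi_1-\ell^{-1}\tilde E\tilde\psi_2 .$$
If $\tilde\psi=0$, then $\psi_2$ is a multiple of a solution of $Lf=k^3f$. So the map $\psi\mapsto\tilde\psi$ is injective for $\ell\ne k$, and it conjugates the two monodromy matrices. The values $\Lambda(\ell)$ therefore agree for $\ell\neq k$, and by continuity for $\ell=k$. This proves $(i)$.

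For $(ii)$, use $a_j=\mu_j-Q_j$, $\tilde a_j=\mu_{j+1}-Q_j$ and (\ref{QD}) to obtain
\begin{gather*}
|\tilde a|^2-|a|^2=-2\sum_iQ_i\theta_i'=-2\sum_iQ_i'+2(\tilde E-E),\\
(\tilde a_{j-1}-\tilde a_j)-(a_{j-1}-a_j)=3\mu_j-\sum_iQ_i .
\end{gather*}
Hence $\tilde V_j=V_j+2\mu_j'$. Since $\mu_j$ is the logarithmic derivative of a solution of $H_jf=0$, (\ref{INT}) gives $\tilde H_j(\partial-\mu_j)=(\partial-\mu_j)H_j$. Apply this identity to $e^{\varphi_j}$ and to $\psi_j$.\fim

\section{Spectral estimates}

For $k\ge1$ we use the quantities
\begin{gather*}
|f|_k^2=\sum_n(|n|+k)|\widehat f(n)|^2,\\
\|Z\|_k^2=\sum_n\frac{|\widehat a(n)|^2}{|n|+k}+\frac{\|E\|_4}k,\qquad
\eps_k(Z)^2=\sum_n\frac{k|\widehat a(n)|^2}{n^2+k^2}+\frac{\|E\|_4}k .
\end{gather*}
The quantity $\|Z\|_k$ decreases in $k$, and $\eps_k^2\le2\|Z\|_k^2$. For dyadic $M$ and $-1/2\le s<0$, summation over dyadic $k$ gives
\begin{equation}\label{SUM}
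\sum_{k\ge M}k^{2s+1}\eps_k^2\ \lesssim\ \sum_n(|n|+M)^{2s}|\widehat a(n)|^2+M^{2s}\|E\|_4 .
\end{equation}
For $s=-1/2$, the right side is $\|Z\|_M^2$.

We begin with a form of Trudinger's inequality; see \cite{O}.

\begin{lemm}\label{L31}
Let $c\ge0$, $m,q\ge1$ and $mq\ge2$. If $|f|_k\le C_0$, then
\begin{equation}\label{EXP}
\big\||f|^me^{c|f|}\big\|_q\lesssim\|f\|_2^{2/q}\,|f|_k^{m-2/q},
\end{equation}
with a constant independent of $k\geq1$.
\end{lemm}

\dem Split $f$ at a frequency $M\ge1$. For $q\ge2$, the Hausdorff--Young and H\"older inequalities give
$$\|f\|_q\le CM^{-1/q}\big(M^{1/2}\|f\|_2+\sqrt q\,|f|_k\big).$$
Taking $M=|f|_k^2/\|f\|_2^2$, we get $\|f\|_q\le C\sqrt q\,\|f\|_2^{2/q}|f|_k^{1-2/q}$ with $C$ absolute. Now expand the exponential in a power series.\fim

It follows that $f\mapsto e^f$ is Lipschitz from bounded subsets of $H^{1/2}$ to $L^q$, for every $q<\infty$. Likewise, $Z\mapsto E\in L^q$ is Lipschitz on bounded subsets of $\PP^{-1/2}$. In particular, $\|Z\|_k\to0$ as $k\to\infty$, uniformly on compact sets.

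\begin{lemm}\label{L32}
There is $\eps_*>0$ with the following property. If $Z$ is smooth, $k\ge1$ and $\|Z\|_k\le\eps_*$, then $k$ is regular, $\frac12\le[r_j]\le2$, and
\begin{gather}
|\theta|_k\lesssim\|Z\|_k,\qquad\|\theta\|_2\lesssim k^{-1/2}\eps_k,\qquad k[G]+|\rho(k)|\lesssim\eps_k^2,\label{E1}\\
\|k^{-1}q_j-1\|_2^2+\|k^{-1}q_j-1\|_3^3\lesssim k^{-1}\eps_k^2 .\label{E2}
\end{gather}
For fixed $k$, $\theta\in H^{1/2}$ is a Lipschitz function of $(a,E)\in H^{-1/2}\times L^4$ on this set of states. If $\gamma=0$, then
\begin{equation}\label{E3}
\rho(k)=k\sum_n\frac{|\widehat w(n)|^2}{(n+\frac{\sqrt3}2k)^2+\frac94k^2}+O(\|Z\|_k^3).
\end{equation}
\end{lemm}

\dem Let $(Df)_j=f_{j+1}-f_j$. On the plane $f_1+f_2+f_3=0$, the operator $D$ is normal with eigenvalues $\omega^{\pm1}-1$, whose real part is $-3/2$. Hence the symbol of $(\partial-kD)^{-1}$ is $O((|n|+k)^{-1})$.

With $q$ defined from $\theta$ by (\ref{Q}), the differential equation in (\ref{RIC}) takes the form
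$$\theta=(\partial-kD)^{-1}D\big(a+\RR(\theta)\big),\qquad\RR_j(\theta)=q_j-k-k\theta_j .$$
Use (\ref{EXP}) and $\|f\|_2\le k^{-1/2}|f|_k$. For $|\theta|_k,|\vartheta|_k\le1$ we obtain
\begin{align*}
\|\RR(\theta)\|_2&\lesssim k\|\theta\|_2|\theta|_k+k^{-1}\|E\|_4,\\
\|\RR(\theta)-\RR(\vartheta)\|_2&\lesssim k^{1/2}\big(|\theta|_k+|\vartheta|_k+\eps_*\big)|\theta-\vartheta|_k .
\end{align*}
Since $|(\partial-kD)^{-1}Df|_k\lesssim k^{-1/2}\|f\|_2$, the equation is a contraction on the ball $|\theta|_k\le C\|Z\|_k$. The fixed point depends on $(a,E)$ in a Lipschitz way, and it is smooth because it solves (\ref{RIC}).

The linear part $\theta^0=(\partial-kD)^{-1}Da$ satisfies $\|\theta^0\|_2\lesssim k^{-1/2}\eps_k$, and
\begin{equation}\label{E4}
\|\theta-\theta^0\|_2\lesssim\|\theta\|_2|\theta|_k+k^{-2}\|E\|_4 .
\end{equation}
This gives the bound for $\|\theta\|_2$.

The functions $\psi_1=\exp\int(a_1+q_1)$, $\psi_2=r_1\psi_1$ and $\psi_3=r_2\psi_2$ form a positive Floquet solution of (\ref{SP}). Call its multiplier $e^{2\pi\Lambda_0}$. To prove that $k$ is regular, let $\phi$ be a Floquet solution with multiplier $e^{2\pi(\Lambda_0+\lambda)}$, where $\re\lambda\ge0$ and $|\im\lambda|\le1/2$. Put $g_j=\phi_j/\psi_j$. Then $Dg$ solves the linearization of (\ref{RIC}) at $\theta$, so the periodic function $d=e^{-\lambda x}Dg$ satisfies
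$$(\partial+\lambda-kD)d=D\,\RR'(\theta)d,$$
where $\RR'$ is the differential of $\RR$. The symbol bound is unaffected by such a $\lambda$. Hence $|d|_k\le C\eps_*|d|_k$, and $d=0$. The $g_j$ are then equal, and (\ref{SP}) shows that they are constant. So $\Lambda_0=\Lambda(k)$ and $k$ is regular.

The remaining bounds in (\ref{E1}) and (\ref{E2}), and the bound on $[r_j]$, follow from (\ref{EXP}) and (\ref{RHO}).

Finally let $\gamma=0$. By (\ref{RHO}), (\ref{EXP}) and (\ref{E4}), $\rho=\frac k6\|\theta^0\|_2^2+O(\|Z\|_k^3)$. Write $\theta_j^0=\frac2{\sqrt3}\re(\omega^{-j}z)$. Then $|\theta^0|^2=2|z|^2$ and $z'=(\bar\omega-1)(w+kz)$, which gives (\ref{E3}).\fim

The next lemma is the converse estimate. It requires no smallness of $Z$ when $\gamma\le0$. We write $\Pi_k$ for the projection onto the frequencies $|n|\le k$, and $E_+=\max(E,0)$.

\begin{lemm}\label{L33}
Let $Z$ and $Z^0$ be isospectral smooth states, and let $M$ be dyadic with $\|Z^0\|_M\le\eps_*$. Assume that $\gamma\le0$ or that $\|Z\|_M\le\eps_*$. Then, for $k\ge M$,
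\begin{equation}\label{AP0}
\|\Pi_ka\|_2^2\lesssim k\,\eps_k(Z^0)^2+\|E_+\|_4 .
\end{equation}
Consequently, for $-1/2\le s<0$,
\begin{equation}\label{AP}
\sum_n(|n|+M)^{2s}|\widehat a(n)|^2\lesssim\sum_n(|n|+M)^{2s}|\widehat{a^0}(n)|^2+M^{2s}\big(\|E^0\|_4+\|E_+\|_4\big).
\end{equation}
\end{lemm}

\dem Every $k\ge M$ is regular for $Z$. By (\ref{RHO}), and (\ref{E1}) applied to $Z^0$,
$$\sigma:=k[G]+k^{-1}[|E|/r_2]=3\rho(k)+2k^{-1}[E_+/r_2]\lesssim\eps_k(Z^0)^2+k^{-1}\|E_+\|_4\lesssim1 .$$
Pointwise we have $|\theta_j|+|r_j-1|\lesssim G^{1/2}+G$. Hence each of the functions $k\theta_j$ and $q_j-k$ is the sum of a function of $L^2$ norm $O((k\sigma)^{1/2})$ and a function of $L^1$ norm $O(\sigma)$.

By (\ref{RIC}), $Da=\theta'-D(q-k)$. Since $\|\Pi_kf\|_2\lesssim k^{1/2}\|f\|_1$, we obtain $\|\Pi_ka\|_2^2\lesssim k(\sigma+\sigma^2)\lesssim k\sigma$. This is (\ref{AP0}). Multiply it by $k^{2s}$, sum over dyadic $k\ge M$, and use (\ref{SUM}) to get (\ref{AP}).\fim

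Now fix $-1/2\le s<0$ and a set $K_0$ of smooth states that is precompact in $\PP^s$. We associate with it a larger set $K$ and a dyadic number $\kappa$. Recall that a bounded subset of $H^s$ is precompact if and only if $\sum_n(|n|+M)^{2s}|\widehat a(n)|^2\to0$ uniformly on it as $M\to\infty$.

If $\gamma\le0$ on $K_0$, let $K$ consist of all smooth states isospectral to an element of $K_0$. By (\ref{AP}), $K$ is precompact in $\PP^s$. Choose $\kappa$ with $\sup_K\|Z\|_\kappa\le\eps_*/2$. This set is invariant under $S(t)$ and $B_k$.

In general, put
$$\NN(Z)=\|a_1\|_{H^{-1/2}}+\|a_2\|_{H^{-1/2}},\qquad R=2+\sup_{K_0}\NN .$$
Let $K$ consist of the smooth states that are isospectral to an element of $K_0$ and satisfy
\begin{equation}\label{KDEF}
\NN(Z)\le R,\qquad\|Z\|_\kappa\le\eps_* .
\end{equation}
The first condition bounds $\|E\|_4$ independently of $\kappa$. So (\ref{AP}) shows that, for $\kappa$ large, $K$ contains $K_0$, is precompact in $\PP^s$, and satisfies $\sup_K\|Z\|_\kappa\le\eps_*/2$.

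In both cases
\begin{equation}\label{TAU}
\tau_k:=\sup_K\|Z\|_k\to0\quad(k\to\infty),\qquad\|B_kZ-Z\|_{H^{-1/2}}\lesssim\tau_k\quad(Z\in K).
\end{equation}
In particular, $\|B_kZ\|_\kappa\le\eps_*$ for $Z\in K$ and $k$ large.

\section{Estimates in Lagrangian coordinates}

We keep $K_0$, $K$ and $\kappa$ as above, and we fix $j\in\{1,2\}$. Constants may depend on $K$, and all limits are uniform on $K$.

For $Z\in K$ and dyadic $\ell\ge\kappa$, let $X_\ell$ be a primitive of $q_j(\ell)$, and put
$$\xi_\ell=X_\ell/[q_j(\ell)],\qquad c_\ell=[\xi_\ell-x],\qquad\zeta_\ell=\xi_\ell'-1 .$$
Then $\xi_\ell$ is an increasing diffeomorphism of $\R$, the function $\xi_\ell-x$ is periodic, and $\xi_\ell$ is determined by $Z$ and $c_\ell$. By (\ref{RIC}), the normalizing constant $[q_j(\ell)]$ is the same for isospectral states. By (\ref{E2}),
\begin{equation}\label{XI}
\|\zeta_\ell\|_2^2+\|\zeta_\ell\|_3^3\lesssim\ell^{-1}\eps_\ell^2,\qquad\|\xi_\ell-x-c_\ell\|_\infty\lesssim\tau_\ell .
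\end{equation}

For dyadic $\kappa\le\ell<m$, a \emph{marked state} is a triple $Y=(Z,\xi_\ell,\xi_m)$. Its \emph{graph} is the periodic function
$$P(Y)=\xi_m\circ\xi_\ell^{-1}-{\rm id}.$$
The flow $S(t)$ acts on marked states through (\ref{X}). For large $k$, we let $B_k$ act on them by
\begin{equation}\label{BX}
\tilde X_\ell=X_\ell+\log(1-y_\ell),\qquad y_\ell=q_j(\ell)/q_j(k),
\end{equation}
and by the same formula for $m$.

To justify this definition, let $d=\theta_j(\ell)-\theta_j(k)$. Then $\|d\|_{H^{1/2}}\lesssim1$ by (\ref{E1}), and $\|d'\|_2\lesssim k$ by (\ref{RIC}) and (\ref{E2}). Splitting $d$ at frequency $k^2$ gives $\|d\|_\infty\lesssim\sqrt{\log k}$. Hence
\begin{equation}\label{YS}
0<y_\ell\le\ell k^{-1}e^{C\sqrt{\log k}}\to0\qquad(k\to\infty).
\end{equation}
In the notation of Lemma \ref{L24}, we have $\tilde X_\ell=\log\tilde\psi_j-\tilde\varphi_j$, where $\psi$ is the positive Floquet solution with parameter $\ell$. Since $\ell$ is regular for $B_kZ$, it follows that $\tilde X_\ell$ is a primitive of $\tilde q_j(\ell)$. By Lemma \ref{L24}$(ii)$, $B_k$ maps marked solutions to marked solutions.

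The next lemma is the central estimate. It says that, on graphs, one Darboux step is a time step of length $-\delta$, where
$$\delta=1/(2k^2).$$

\begin{lemm}\label{L41}
Fix $\ell<m$. For a marked state over $K$, put
$$\Omega=\xi_\ell'\,\xi_m'\,\big(q_{j+1}(m)-q_{j+1}(\ell)\big),$$
and define $\VV(Y)$ by $[\chi\VV(Y)]=[\chi(\xi_\ell)\Omega]$ for periodic test functions $\chi$. Then $\VV$ is bounded in $H^{-2}$, and
$$\frac d{dt}P(Y)=\VV(Y),\qquad P(B_kY)=P(Y)-\delta\,\VV(Y)+o(\delta)\quad\text{in }H^{-2}.$$
The first identity holds along marked solutions, and the second as $k\to\infty$.
\end{lemm}

\dem By (\ref{EXP}) and (\ref{E1}), $\Omega$ is bounded in $L^2$. Since $H^2\subset C^1$, it suffices to test against functions with $\|\chi\|_{C^1}\le1$. A change of variables gives
\begin{equation}\label{TEST}
[\chi P]=[\chi(\xi_\ell)(\xi_m-\xi_\ell)\xi_\ell'] .
\end{equation}
Suppose that $\xi_\ell$ and $\xi_m$ depend on a parameter, and denote its derivative by a dot. The derivative of $\chi(\xi_\ell)\xi_\ell'$ is $(\chi(\xi_\ell)\dot\xi_\ell)'$. After an integration by parts, the derivative of the right side of (\ref{TEST}) is therefore
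\begin{equation}\label{AREA}
\big[\chi(\xi_\ell)\,(\dot\xi_m\xi_\ell'-\dot\xi_\ell\xi_m')\big].
\end{equation}
Along the flow, (\ref{X}) gives $\dot\xi_m\xi_\ell'-\dot\xi_\ell\xi_m'=\Omega$, because the terms containing $a_{j+2}$ cancel. This proves the first identity.

For the second, interpolate (\ref{BX}) by $X_\ell^\sigma=X_\ell+\log(1-\sigma y_\ell)$, $0\le\sigma\le1$, and do the same for $m$. With $Q_i=q_i(k)$, (\ref{RIC}) gives
$$y_\ell'/y_\ell=q_{j+1}(\ell)-q_j(\ell)-Q_{j+1}+Q_j .$$
Since $q_j(\ell)=Q_jy_\ell$, we obtain
$$\partial_\sigma X_\ell^\sigma=\frac{-y_\ell}{1-\sigma y_\ell},\qquad
\partial_xX_\ell^\sigma=\frac{y_\ell}{1-\sigma y_\ell}\Big((1-\sigma)Q_j+\sigma Q_{j+1}-\sigma q_{j+1}(\ell)\Big).$$
The terms containing $Q_j$ and $Q_{j+1}$ in the last bracket cancel in (\ref{AREA}). What remains is the exact formula
$$[\chi P(B_kY)]-[\chi P(Y)]=-\frac1{k^2}\int_0^1\sigma\left[\frac{\chi(\xi_\ell^\sigma)\,\Omega}{r_j(k)^2(1-\sigma y_\ell)(1-\sigma y_m)}\right]d\sigma .$$
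By (\ref{YS}), the functions $y_\ell$, $y_m$ and $\xi_\ell^\sigma-\xi_\ell$ tend to $0$ uniformly. By (\ref{EXP}) and (\ref{E1}), $r_j(k)^{-2}\to1$ in $L^2$. So the integral tends to $\frac12[\chi(\xi_\ell)\Omega]$.\fim

The graph determines $a_j$ up to a translation, in the following quantitative sense.

\begin{lemm}\label{L42}
Let $Y$ and $Y^\sharp$ be marked states over $K$ with the same $\ell<m$. Put $c=c_m-c_m^\sharp$ and $d=\|P(Y)-P(Y^\sharp)\|_{H^{-2}}$. Then
$$\|a_j-a_j^\sharp(\cdot+c)\|_{H^{-2}}\lesssim\tau_\ell+\big|[q_j(\ell)]-[q_j^\sharp(\ell)]\big|+\ell\,(\tau_m+d+d^{1/5}),$$
with a constant independent of $\ell$ and $m$.
\end{lemm}

\dem Write $P=P(Y)$ and $P^\sharp=P(Y^\sharp)$. Since $P+{\rm id}$ is increasing, $P$ has variation at most $4\pi$ over a period, and $|\widehat P(n)|\lesssim1/|n|$ for $n\neq0$. Hence $\|P-P^\sharp\|_2\lesssim M^2d+M^{-1/2}$ for every $M\ge1$, which gives $\|P-P^\sharp\|_2\lesssim d+d^{1/5}$.

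By (\ref{XI}), $P=\xi_\ell^{-1}-{\rm id}+c_m+O(\tau_m)$. The inverse of $\xi_\ell^\sharp(\cdot+c)$ is $(\xi_\ell^\sharp)^{-1}-c$. The $L^1$ distance between two increasing maps that commute with translation by $2\pi$ equals the distance between their inverses, since both measure the area between the graphs. Thus
$$\|\xi_\ell-\xi_\ell^\sharp(\cdot+c)\|_1\lesssim\tau_m+d+d^{1/5}.$$
Recall that $q_j(\ell)=[q_j(\ell)]\,\xi_\ell'$, that $[q_j(\ell)]\le2\ell$, and that $L^1\subset H^{-1}$. The lemma therefore follows from the estimate
$$\|a_j+q_j(\ell)-\ell\|_{H^{-2}}\lesssim\tau_\ell .$$
To prove it, note that the three functions $a_i+q_i(\ell)-\ell$ have differences $\theta_i(\ell)'$ and sum $\ell G-E/(\ell r_2)$. Now apply (\ref{E1}).\fim

Next we determine the translation. Here the square summability built into the $H^{-1/2}$ norm is essential.

\begin{lemm}\label{L43}
Let $Z(t)\in K$ be a solution on $[-T,T]$, let $m\geq\kappa$ be dyadic, and let $\xi_m$ evolve by (\ref{X}) with $c_m(0)=0$. Then
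$$\big|c_m(t)-(m+[a_j])\,t\big|\lesssim(1+T)\tau_m^2,$$
with a constant independent of $m$.
\end{lemm}

\dem Introduce $\xi_\ell$ for all dyadic $\ell\ge m$, with $c_\ell(0)=0$, and consider the graph $P$ of the pair $(\ell,2\ell)$. By (\ref{TEST}) with $\chi=1$, Poincar\'e's inequality and (\ref{XI}),
$$[P]=c_{2\ell}-c_\ell+[(\xi_{2\ell}-\xi_\ell)\zeta_\ell]=c_{2\ell}-c_\ell+O(\tau_\ell^2/\ell).$$
By Lemma \ref{L41},
$$\frac d{dt}[P]=\big[(1+\zeta_\ell)(1+\zeta_{2\ell})(\ell+g)\big],\qquad g=q_{j+1}(2\ell)-q_{j+1}(\ell)-\ell .$$
The functions $\zeta_\ell$ and $\zeta_{2\ell}$ have mean zero. By (\ref{RIC}) and (\ref{E1}), $[g]=\rho(2\ell)-\rho(\ell)=O(\eps_\ell^2)$. The quadratic and cubic terms are $O(\eps_\ell^2)$ by (\ref{E2}) and (\ref{XI}). Hence $\frac d{dt}[P]=\ell+O(\eps_\ell^2)$, and
$$\big|(c_{2\ell}(t)-2\ell t)-(c_\ell(t)-\ell t)\big|\lesssim\int_{-T}^T\eps_\ell(Z(t'))^2\,dt'+\tau_\ell^2/\ell .$$
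By (\ref{SUM}), the sum of the right side over dyadic $\ell\ge m$ is $O((1+T)\tau_m^2)$.

It remains to show that $c_\ell(t)-\ell t\to[a_j]t$ as $\ell\to\infty$, for this one smooth solution. By (\ref{X}) and (\ref{RIC}),
$$\dot c_\ell=\big[(1+\zeta_\ell)(q_{j+1}(\ell)-a_{j+2})\big]=\ell+[a_j]+O(\eps_\ell^2)-[\zeta_\ell a_{j+2}].$$
The last term is at most $\|\zeta_\ell\|_2\|a\|_2$, which tends to $0$ uniformly on $[-T,T]$.\fim

We can now approximate the flow by iterated Darboux transformations.

\begin{lemm}\label{L44}
There is $T>0$, arbitrary if $\gamma\le0$ on $K_0$, such that for all large $k$
\begin{equation}\label{IN}
B_k^nS(t)Z\in K\qquad\text{whenever }\ Z\in K_0,\quad|t|\le T,\quad0\le n\delta\le T .
\end{equation}
Moreover, for fixed $\ell<m$,
\begin{equation}\label{APX}
\|P(B_k^nY)-P(S(-n\delta)Y)\|_{H^{-2}}\to0\qquad(k\to\infty),
\end{equation}
uniformly for marked states $Y$ over $K_0$ and $0\le n\delta\le T$.
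\end{lemm}

\dem If $\gamma\le0$, the set $K$ is invariant and (\ref{IN}) is clear.

In general, we use that the $H^{-2}$ and $H^{-1/2}$ topologies are uniformly equivalent on the precompact set of translates of $K$. By Lemma \ref{L42}, we can therefore choose $\ell$, then $m$, then $\eta>0$ with the following property. If two isospectral marked states over $K$ have graphs at distance at most $\eta$ in $H^{-2}$, for both $j=1$ and $j=2$, then their values of $\NN$ differ by at most $1$.

By Lemma \ref{L41}, as long as we stay in $K$, the map $S(t)$ moves these graphs by at most $C_1|t|$. For large $k$, the map $B_k$ moves them by at most $C_1\delta$. Take $T=\eta/(2C_1)$. As long as the states in (\ref{IN}) stay in $K$, they satisfy
$$\NN\le R-1,\qquad\|\cdot\|_\kappa\le\eps_*/2,$$
which improves (\ref{KDEF}). By continuity and Lemma \ref{L22}, $S(t)Z$ exists and stays in $K$ for $|t|\le T$. By (\ref{TAU}), for large $k$ one more Darboux step cannot leave $K$ either. Induction on $n$ gives (\ref{IN}).

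To prove (\ref{APX}), put $P_n(t)=P(B_k^nS(t)Y)$. Since $t\mapsto B_k^nS(t)Y$ is a marked solution, Lemma \ref{L41} gives
$$\|\dot P_n\|_{H^{-2}}\lesssim1,\qquad P_{n+1}(t)=P_n(t)-\delta\dot P_n(t)+o(\delta).$$
For $-T\le t\le0$, let $\bar P_n(t)=k\int_0^{1/k}P_n(t+\sigma)\,d\sigma$. Then $\bar P_n-P_n=O(1/k)$, and the second time derivative of $\bar P_n$ is $O(k)$. By Taylor's formula,
$$\bar P_{n+1}(t)=\bar P_n(t-\delta)+O(k\delta^2)+o(\delta)=\bar P_n(t-\delta)+o(\delta).$$
Iterating at most $T/\delta$ times, we get $\bar P_n(0)=\bar P_0(-n\delta)+o(1)$. This is (\ref{APX}).\fim

\noindent\textbf{Proof of Theorem \ref{T1}.} Let $K_0$ and $T$ be as in Lemma \ref{L44}, and let $Z^N\in K_0$ be a Cauchy sequence in $\PP^s$. We claim that $S(t)Z^N$ is Cauchy in $C([-T,0];H^s)$.

Fix $j$ and $\ell<m$, and mark each $Z^N$ with $c_\ell=c_m=0$. Call the marked state $Y^N$. For fixed large $k$, the map $B_k$ is uniformly continuous in the variables $(Z,c_\ell,c_m)\in K\times\R^2$. This follows from Lemma \ref{L32}, (\ref{BX}) and (\ref{YS}). By (\ref{TEST}), the graph $P\in H^{-2}$ is also uniformly continuous in these variables. Hence $P(B_k^nY^N)$ is Cauchy in $N$, for each of the finitely many $n$ with $n\delta\le T$.

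Let $k\to\infty$, and use (\ref{APX}) and the Lipschitz continuity of graphs in time. We conclude that $P(S(t)Y^N)$ is Cauchy in $C([-T,0];H^{-2})$.

The numbers $[a_j^N]$ and $[q_j^N(\ell)]$ are constant in time and converge as $N\to\infty$. By Lemma \ref{L43},
$$\limsup_{N,N'\to\infty}\ \sup_{|t|\le T}|c_m^N(t)-c_m^{N'}(t)|\lesssim(1+T)\tau_m^2 .$$
A translation by $c$ changes $a_j$ by $O(|c|)$ in $H^{-2}$. So Lemma \ref{L42} gives
$$\limsup_{N,N'\to\infty}\ \sup_{-T\le t\le0}\|a_j^N(t)-a_j^{N'}(t)\|_{H^{-2}}\lesssim\tau_\ell+\ell\tau_m+(1+T)\tau_m^2 .$$
Let $m\to\infty$ and then $\ell\to\infty$. The left side vanishes for $j=1,2$, and $a_3=-a_1-a_2$. Since $K$ is precompact in $\PP^s$, the claim follows.

Equation (\ref{MB}) is invariant under $w(t,x)\mapsto\bar w(-t,-x)$. So, after decreasing $T$ if $\gamma$ is not everywhere nonpositive, the claim holds on $[-T,T]$.

Smooth states are dense. If $\gamma\le0$, then $T$ is arbitrary, and the claim gives the continuous extension in $(ii)$. The group law passes to the limit. The Fourier truncations of a compact set of data form a precompact set $K_0$, so the orbit of that compact set lies in the closure of $K$.

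For $(i)$, fix $Z_*\in\PP^s$. There are a neighborhood $\mathcal U$ of $Z_*$, a time $T>0$ and a dyadic $M$ such that every smooth solution starting in $\mathcal U$ exists on $[-T,T]$ and satisfies there
$$\NN\le M,\qquad\|Z(t)\|_M\le\eps_* .$$
Indeed, otherwise we could find smooth states $Z^N\to Z_*$ that violate this statement with $T=1/N$ and $M=2^N$. This contradicts (\ref{IN}) for $K_0=\{Z^N\}$.

Now let $Z^N$ be any Cauchy sequence of smooth states in $\mathcal U$. By (\ref{AP}), the set $\{S(t)Z^N:|t|\le T,\ N\ge1\}$ is precompact in $\PP^s$. Take this set as $K_0$, and apply the claim on finitely many consecutive intervals. We find that $S(t)Z^N$ is Cauchy in $C([-T,T];H^s)$, which proves $(i)$.\fim

\noindent\textbf{Proof of Theorem \ref{T3}.} Part $(i)$ follows from Lemmas \ref{L21}--\ref{L23} and the uniqueness of smooth solutions of (\ref{GB}). The number $\lambda_0$ only adds a constant to $v_0$, so it does not change $u_t(0)$.

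For $(ii)$, the preceding proof shows that $w^N$ converges in $C([-T,T];H^s)$. Hence $E^N$ converges in $C([-T,T];L^q)$ for all $q<\infty$, and (\ref{MI}) gives the convergence of $u^N+2|w^N|^2$.

We drop the index $N$. Let $\phi_j$ be the primitive of $a_j$ for which $\phi_j-[a_j]x$ has mean zero. Put
$$g_2=e^{-\phi_2}f,\qquad g_3=e^{-\phi_3}(\partial-a_2)f,\qquad g_1=e^{-\phi_1}Af .$$
Then $Lf=\lambda f$ becomes
$$g_1'=\lambda e^{\phi_2-\phi_1}g_2,\qquad g_2'=e^{\phi_3-\phi_2}g_3,\qquad g_3'=e^{\phi_1-\phi_3}g_1-Ee^{\phi_2-\phi_3}g_2 .$$
The coefficients converge in $C([-T,T];L^1_{\rm loc})$. So the solutions with a prescribed value at $x=0$ converge locally uniformly, and $f=e^{\phi_2}g_2$ converges in $C([-T,T];L^2_{\rm loc})$. In the limit system, $g_2\equiv0$ forces $g\equiv0$. This gives the linear independence.\fim

\section{Counterexample below $H^{-1/2}$}

\noindent\textbf{Proof of Theorem \ref{T2}.} For a small fixed $\alpha>0$, take
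$$w_0^N=e^{ix}+\alpha N^{1/2}e^{-iNx}.$$
Then $w_0^N\to w_0$ in $H^s$ for every $s<-1/2$. Suppose that the solutions satisfy $w^N\to w$ in $C([0,T];H^r)$. Put $f=w^N-w$, and let $F$ be the primitive of $f$ with mean zero. Below, $o(1)$ refers to $N\to\infty$ and is uniform in time. The constants do not depend on $\alpha$.

We will show that the area
$$\mathcal A(t)=-[\im(\bar FF')]=-\sum_{n\ne0}\frac{|\widehat f(n)|^2}n$$
has size $\alpha^2$, while the assumed convergence forces it to be $O(\alpha^3)$.

\emph{Step 1: size of $F$.} For dyadic $k$, let $\beta_k=k^{-1/2}\|\Pi_kf\|_2$. By (\ref{AP0}),
$$\beta_k\lesssim k^{-1/2}+\alpha\min(k/N,N/k)^{1/2},$$
and by assumption $\beta_k=o(1)$ for each fixed $k$. Hence, for each fixed $0<\eta<1$,
\begin{equation}\label{C1}
\|F\|_\infty+\|F\|_{H^{1/2}}\lesssim\alpha+o(1),\qquad\|F\|_2=o(1),\qquad\sum_{0<|n|\le\eta N}\frac{|\widehat f(n)|^2}{|n|}\lesssim\eta\alpha^2+o(1).
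\end{equation}

\emph{Step 2: lower bound for the area.} Conservation of the $L^2$ norm gives $N^{-1}\|f\|_2^2=\alpha^2+o(1)$. Conservation of $\rho(k)$ at $k=2N/\sqrt3$, together with (\ref{E3}), gives
$$\frac1N\sum_n\frac{3N^2}{(n+N)^2+3N^2}|\widehat f(n)|^2=\alpha^2+O(\alpha^3)+o(1).$$
Subtracting, we obtain
$$N^{-1}\sum_{|n+N|>N/2}|\widehat f(n)|^2\lesssim\alpha^3+o(1).$$
Thus the frequencies $|n+N|\le N/2$ contribute at least $\frac23\alpha^2-C\alpha^3-o(1)$ to $\mathcal A$. Only the frequencies $n>0$ contribute negatively. By (\ref{C1}), their contribution is $O(\eta\alpha^2+\alpha^3/\eta)+o(1)$. With $\eta=\alpha^{1/2}$,
\begin{equation}\label{C2}
\mathcal A(t)\ge\tfrac23\alpha^2-C\alpha^{5/2}-o(1).
\end{equation}

\emph{Step 3: upper bound for the area.} Since $[a]=0$, there are positive periodic functions $p_j$ with $p_j'=(a_{j+1}-a_j)p_j$ and $[p_j]=1$. For $\gamma=0$ the system (\ref{SYS}) is invariant under cyclic permutations of the indices. So (\ref{CL}) gives $\partial_tp_j+(a_{j+2}p_j)'=0$ for every $j$. The same holds for the functions $p_j^N$ attached to $w^N$.

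Let
$$\Gamma=\tfrac2{\sqrt3}\re(\omega^{-j-2}F),\qquad\Delta=-2\im(\omega^{-j-2}F).$$
Then $a_{j+2}^N-a_{j+2}=\Gamma'$ and $p_j^N=p_je^\Delta/[p_je^\Delta]$. By (\ref{C1}), $[p_je^\Delta]=1+o(1)$ and $p_j^N\to p_j$ in $L^2$. Testing the two conservation laws against a smooth function $g(t,x)$, we get, for each $T_1\le T$,
$$\int_0^{T_1}\big[g'p_j\,\Gamma'e^\Delta\big]dt=o(1).$$
The space $H^{1/2}\cap L^\infty$ is an algebra, so $e^\Delta=1+\Delta+O(\alpha^2)+o(1)$ in $H^{1/2}$. Also $\|\Gamma'\|_{H^{-1/2}}\lesssim\alpha+o(1)$, and
$$\Gamma'\Delta=\tfrac12(\Gamma\Delta)'+\tfrac2{\sqrt3}\im(\bar FF').$$
The terms $\Gamma'$ and $(\Gamma\Delta)'$ tend to $0$ as distributions. Therefore
\begin{equation}\label{C3}
\int_0^{T_1}\big[g'p_j\,\im(\bar FF')\big]dt=O_g(\alpha^3)+o(1).
\end{equation}

We have $(\log(p_1/p_2))'=3a_2$, which does not vanish identically at $t=0$. So $1/p_1$ and $1/p_2$ are linearly independent for $t\in[0,T_1]$, if $T_1$ is small. We can then choose a smooth function $h(t,x)$ in their span with $[h/p_1]=0$ and $[(1-h)/p_2]=0$.

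Apply (\ref{C3}) with $j=1$ and $g'=h/p_1$, then with $j=2$ and $g'=(1-h)/p_2$, and add the results. We obtain
$$\frac1{T_1}\int_0^{T_1}\mathcal A(t)\,dt=O(\alpha^3)+o(1).$$
For small $\alpha$ this contradicts (\ref{C2}).

The constant in the last estimate depends on $T_1$, and $T_1$ must not exceed $T$. To make $\alpha$ independent of $T$, note that $w$ is smooth and that $g$ can be chosen on one fixed interval near $t=0$. The error $O_g(\alpha^3)$ in (\ref{C3}) is the integral of a term that is $O(\alpha^3)$ at each time, so it is $O(T_1\alpha^3)$ with a constant independent of small $T_1$. Hence one choice of $\alpha$ works for all $T$ and $r$.\fim

\end{document}
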